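\documentclass[11pt,a4paper]{article}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{latexsym}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}

\newcommand{\prf}{{\em Proof}. }
\newcommand{\qed}{\hspace*{\fill}$\Box$}

\newcommand{\IR}{{\mathbb R}}
\newcommand{\IZ}{{\mathbb Z}}
\newcommand{\IC}{{\mathbb C}}
\newcommand{\IH}{{\mathbb H}}

\newcommand{\ku}{{\cal U}}
\newcommand{\km}{{\cal M}}
\newcommand{\inj}{{\rm inj}}
\newcommand{\vol}{{\rm vol}}
\newcommand{\tr}{{\rm tr}}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\centerline{\Large\bf Compact hyperk\"ahler manifolds:}}
\smallskip
{\centerline{\Large\bf curvature and closed geodesics}}

\bigskip

\bigskip

The projectivity criterion and the description of the K\"ahler cone in
\cite{Huy} belong to the complex geometry of a compact hyperk\"ahler
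manifold $X$. Much less is known about the Ricci-flat metrics in its
K\"ahler classes, especially when they collapse. We show that for every
such metric the maximum $\kappa$ of the sectional curvature, the
injectivity radius and the length $\ell$ of a shortest closed geodesic
determine each other:
$$\frac{2\pi}{\sqrt\kappa}\ \leq\ 2\,\inj(X)\ \leq\ \ell\ \leq\
\frac{4\pi}{\sqrt\kappa}.$$
The constants do not depend on the dimension, and nothing is assumed about
the volume, the diameter or the second Betti number. The first inequality
is a hyperk\"ahler version of Klingenberg's estimate in positive
curvature. The last one bounds the whole curvature tensor in terms of
$\ell$. As consequences we answer Gromov's question on $\ell$ and the volume
for these metrics, and we obtain a compactness criterion like those of
Mahler and Mumford. Earlier work, and what is left open, are discussed
in {\bf 6}.

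\bigskip

\bigskip

{\centerline{\bf The curvature of a hyperk\"ahler metric}}
{\centerline{\bf and maximum principles on the loop space}}

\bigskip

\noindent
{\bf 1.} Throughout, $(X,g,I,J,K)$ is a compact {\it simply connected}
hyperk\"ahler manifold of real dimension $4n>0$. It is a product of
irreducible ones. If $X$ is irreducible, then $H^2(X,{\cal O})$ is spanned
by the conjugate of the holomorphic symplectic form \cite{Beauville}.
The metric is Ricci-flat and not flat, so $\kappa>0$. Closed geodesics are
understood to be non-constant.

The quaternions $\IH$ act on $TX$. Each
$a\in{\rm Im}\,\IH\cong\IR^3$ defines a closed form
$\omega_a=\langle a\,\cdot,\cdot\rangle$. We put
$R(x,y)=[\nabla_x,\nabla_y]-\nabla_{[x,y]}$. For all $a\in\IH$ one has
\begin{equation}\label{inv}
R(x,y)\,a=a\,R(x,y),\qquad R(ax,ay)=|a|^2R(x,y).
\end{equation}
The right hand side of the K\"ahler identity
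$$\langle R(y,x)x,y\rangle+\langle R(Iy,x)x,Iy\rangle
=\langle R(x,Ix)Iy,y\rangle=:B(x,y)$$
changes sign when $y$ is replaced by $Jy$. Hence
\begin{equation}\label{trace}
\sum_{a=1,I,J,K}\langle R(ay,x)x,ay\rangle=0.
\end{equation}

\medskip

{\it The maximum $\kappa$ is attained on a plane which is a complex line for
one of the complex structures $a\in{\rm Im}\,\IH$, $|a|=1$.}

\bigskip

Indeed, let $\kappa'$ be the maximum over these planes. By (\ref{trace})
one has $\kappa'\geq0$. Let $x,y$ be orthonormal with $y\notin\IH x$.
After rotating $I,J,K$ we can write $y=I(x\cos\phi+z\sin\phi)$ with a unit
vector $z\perp\IH x$. Diagonalizing a symmetric $2\times2$ matrix gives an
orthonormal basis $u,w$ of the span of $x,z$ with
$$\tfrac12(x\wedge y+Ix\wedge Iy)=\lambda\,u\wedge Iu-(1-\lambda)\,w\wedge Iw,
\qquad \lambda=\tfrac12(1+\cos\phi).$$
Put $v=Jw$. By (\ref{inv}) the curvature of the plane spanned by $x,y$ is
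$$S+2\lambda(1-\lambda)B(u,v),\qquad
S=\lambda^2B(u,u)+(1-\lambda)^2B(v,v).$$
Now $S\leq\kappa'$. Also $S+4\lambda(1-\lambda)B(u,v)\leq\kappa'$, because
this is the average over $\theta$ of the holomorphic sectional curvature of
the unit vector $\sqrt\lambda\,u+\sqrt{1-\lambda}\,e^{I\theta}v$.
Taking the mean of the two inequalities yields $\kappa=\kappa'$.

\bigskip

Let $\Lambda$ be the Hilbert manifold of $H^1$-loops $c:\IR/\IZ\to X$.
We write $E(c)=\int|c'|^2ds$ for the energy, $c''=\nabla_sc'$ and
$\Lambda_L=\{E<L^2\}$. If $N$ is large compared to $L$, then every
$c\in\Lambda_L$ has an inscribed geodesic polygon $p(c)$ with vertices
$c(i/N)$. It is joined to $c$ by a path of loops of energy $\leq E(c)$,
along which the vertices are fixed and each arc stays in a small convex
ball \cite[\S16]{Milnor}. We shall use the following standard fact twice.

\bigskip

{\it Let $\ku$ be a connected component of $\Lambda_L$ and let $L_0<L$.
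Any sequence $c_k\in\ku$ with $E(c_k)\leq L_0^2$ has a subsequence which
converges uniformly and weakly in $H^1$ to a loop $c\in\ku$, and along it
$E(c)\leq\liminf E(c_k)$.}

\bigskip

The limit lies in $\ku$ because $p(c_k)\to p(c)$ in $\Lambda_L$.

\bigskip

\bigskip

\noindent
{\bf 2.} For $a\in{\rm Im}\,\IH$ consider the one-form
$\alpha_a(Y)=\int\langle Y,ac'\rangle\,ds$ on $\Lambda$. Its integral along a
path of loops is the $\omega_a$-area of the cylinder swept out. In
particular, $\alpha_a$ is closed. Large curvature forces these forms to have
periods already on a space of short loops:

\begin{theorem}\label{upper}---
Let $L>4\pi/\sqrt\kappa$. Then there is a sphere $S^2\to X$ which is
non-zero in $H_2(X,\IR)$ and is swept out by loops of length $<L$.
Moreover, $\ell\leq4\pi/\sqrt\kappa$.
\end{theorem}

\prf Let $\ku$ be the component of $\Lambda_L$ containing the constant loops.
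We show that some $\alpha_a$ is not exact on $\ku$. A closed path in $\ku$
with a non-zero period, based at a constant loop, then gives the sphere.
Furthermore, $\ku$ must then contain a closed geodesic, since otherwise the
gradient flow of $E$ would allow us to deform this path into the constant
loops. Letting $L$ decrease to $4\pi/\sqrt\kappa$ gives the last assertion.

Suppose that all $\alpha_a$ are exact on $\ku$. Then there is a smooth map
$$A:\ku\to{\rm Im}\,\IH,\qquad d\langle A,a\rangle=\alpha_a,$$
which vanishes on constant loops. Fix $L_0$ with
$4\pi/\sqrt\kappa<L_0<L$ and put $\ku_0=\ku\cap\{E\leq L_0^2\}$.
The difference $A(c)-A(p(c))$ is a sum of line integrals of local
primitives of the $\omega_a$. Hence $A$ is continuous on $\ku_0$ for the
convergence considered in {\bf 1}. In particular, $|A|\leq M$ on $\ku_0$
for some constant $M$.

For a short loop, $\langle A(c),a\rangle$ is up to sign the $\omega_a$-area
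of a small disc bounded by $c$. The isoperimetric inequality for the
symplectic area \cite[Sect.\ 4.4]{MS} gives
\begin{equation}\label{iso}
4\pi|A(c)|\leq(1+o(1))\,E(c)\qquad\hbox{as }E(c)\to0.
\end{equation}
(This is Wirtinger's inequality in small Darboux charts, which can be chosen
uniformly in the point and in the unit vector $a$.)

On the other hand, by {\bf 1} we may assume that $\kappa$ is attained on an
$I$-complex line. The corresponding line in holomorphic normal coordinates
is a holomorphic disc whose Gauss curvature at the centre is $\kappa$. A small
geodesic circle in this disc around the centre, enclosing the area $t$, has
$|A|=t$ and $E=4\pi t-\kappa t^2+o(t^2)$. Thus
$$\frac1E-\frac1{4\pi|A|}\ \longrightarrow\ \frac\kappa{16\pi^2}>\frac1{L_0^2}
\qquad\hbox{as }t\to0.$$
For $\varepsilon,\delta>0$ define
$$h(\mu)=\frac{1+\varepsilon}{4\pi|\mu|}-\delta|\mu|^2
\quad\hbox{on }\IR^3\setminus\{0\},\qquad
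G=\frac1E-h\circ A\quad\hbox{on }\ku_0\cap\{A\ne0\}.$$
We fix $\varepsilon,\delta$ so small that $G>L_0^{-2}+\delta M^2$ on one of
these circles. By (\ref{iso}) there is a constant $C$ with
$G\leq C-\varepsilon/(8\pi|A|)$. So $|A|$ stays away from zero along a
maximizing sequence, and by {\bf 1} the function $G$ attains its maximum at
some loop $c$. As $G\leq E^{-1}+\delta M^2$, we have $E(c)<L_0^2$. Hence $c$ is a
local maximum of $G$ in $\Lambda$. The Euler--Lagrange equation reads
$$c''=\beta c',\qquad
\beta=\tfrac12E(c)^2\,\nabla h(A(c))\in{\rm Im}\,\IH.$$
In particular, $c$ is smooth.

For $a\in\{I,J,K\}$ put $\beta_a=\langle\beta,a\rangle$ and consider the
variation
$$c_t=\exp_c\big(t\,ac'-\tfrac12t^2c''\big).$$
It agrees to second order with an $a$-holomorphic cylinder through $c$.
At $t=0$ we have $\partial_tc=ac'$, $\nabla_tc'=ac''$ and
$\nabla_t\partial_tc=-c''$. With dots denoting derivatives at $t=0$,
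the variation formulae for the energy give
$$\dot E=-2\beta_aE,\qquad
\ddot E=4|\beta|^2E-2\int\langle R(ac',c')c',ac'\rangle.$$
Differentiating
$\frac d{dt}\langle A,b\rangle=\int\langle\partial_tc,bc'\rangle$ gives
$$\langle\ddot A,b\rangle
=\int\big(\langle ac',bac''\rangle-\langle c'',bc'\rangle\big).$$
The two terms cancel for $b\perp a$, and they are equal for $b=a$. Therefore
$$\dot A=E\,a,\qquad \ddot A=-2\beta_aE\,a.$$
Now sum over $a=I,J,K$. The curvature terms disappear by (\ref{trace}), and
we find
\begin{align*}
\sum_a\frac{d^2}{dt^2}\,\frac1E
&=\sum_a\Big(\frac{2\dot E^2}{E^3}-\frac{\ddot E}{E^2}\Big)
=-\frac{4|\beta|^2}E,\\
\sum_a\frac{d^2}{dt^2}\,h(A)
&=E^2\Delta h-2E\langle\beta,\nabla h\rangle
=E^2\Delta h-\frac{4|\beta|^2}E.
\end{align*}
Since $\Delta h=-6\delta$, the three second derivatives of $G$ add up to
$6\delta E^2>0$. This is impossible at a maximum.\qed

\bigskip

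\noindent
{\bf 3.} For the opposite inequality we shall prove that $\Lambda_L$ is
always connected. Let $SX$ be the unit tangent bundle. For $a\in\IH$ let $D_a$
be the vector field on $SX$ whose value at $\xi$ is the horizontal lift of
$a\xi$. Thus $D_1$ generates the geodesic flow, and $[D_a,D_b]$ at $\xi$ is
the vertical vector $-R(a\xi,b\xi)\xi$.

We call a non-empty compact set $\Sigma\subset SX$ {\it integrable} if it is
invariant under the flows of $D_1,D_I,D_J,D_K$ and if $R(a\xi,b\xi)\xi=0$
for all $\xi\in\Sigma$ and $a,b\in\IH$. The brackets then vanish along the
invariant set $\Sigma$, so the four flows commute there. They define an action
of the additive group $\IH\cong\IR^4$ on $\Sigma$. As this group is abelian,
$\Sigma$ carries an invariant probability measure.

Projecting an orbit to $X$ gives a smooth map $f:\IH\to X$, which we call a
{\it leaf}. The orbit itself is a parallel section $\xi$ of $f^*TX$, and
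$df(a)=a\xi$. So $f$ is a totally geodesic isometric immersion. The curvature
of $f^*TX$ is $F(a,b)=R(a\xi,b\xi)$. We call $\Sigma$ {\it flat} if $F=0$ for
all leaves.

We need Bony's maximum principle in the following form
\cite{Bony}, \cite[Prop.\ 4]{BS}:

\bigskip

{\it Let $u\geq0$ be a smooth function and $Y_1,\ldots,Y_m$ smooth vector
fields on a Riemannian manifold. If locally
$\sum\nabla^2u(Y_i,Y_i)\leq C|\nabla u|$, then the zero set of $u$ is
invariant under the flow of each $Y_i$.}

\begin{proposition}\label{leaves}---
If $\Lambda_L$ is disconnected for some $L$, then $SX$ contains a flat
integrable set.
\end{proposition}

\prf Let $\ku$ be a component of $\Lambda_L$ without constant loops.
By {\bf 1} the energy attains its minimum on $\ku$, and the minimizers form
a compact set $\km$ of closed geodesics. After scaling the metric they have
length one.

Let $y$ be a periodic vector field along $\gamma\in\km$. The quadratic form
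$a\mapsto\int\langle R(ay,\gamma')\gamma',ay\rangle$ on $\IH$ has trace zero
by (\ref{trace}). It is at most $|a|^2\int|y'|^2$, because the index form of
$\gamma$ is non-negative. Hence
\begin{equation}\label{stable}
\Big|\int\langle R(ay,\gamma')\gamma',by\rangle\Big|
\leq3\,|a|\,|b|\int|y'|^2\qquad(a,b\in\IH).
\end{equation}
For $y=\gamma'$ this shows that the parallel fields $a\gamma'$ are null for the
index form. So they are Jacobi fields, and $R(a\gamma',\gamma')\gamma'=0$.
By (\ref{inv}) we get $R(a\gamma',b\gamma')\gamma'=0$ for all $a,b$.

\medskip

{\it The set $\{\gamma'(0)~|~\gamma\in\km\}$ is integrable.}
It remains to prove invariance under $D_a$ for $a=I,J,K$. Take $N$ large
and put $s_i=i/N$. Let $P\subset X^N$ be the open set of geodesic polygons in
$\ku$ whose vertices are at the times $s_i$ and whose sides are shorter than
the convexity radius. The function $u=E-1$ is smooth and non-negative on
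$P$, with zero set $\km$. Its gradient at $c$ is $(-2j_i)_i$, where
$j_i=c'(s_i+)-c'(s_i-)$. Define vector fields on $P$ by
$Y_a(c)=(a\,c'(s_i+))_i$.

On $[s_i,s_{i+1}]$ put $y=c'+N(s-s_i)j_{i+1}$, with $j_{i+1}$ extended by
parallel transport. This is a continuous field along $c$, and $ay$ agrees with
$Y_a(c)$ at the vertices. The loop $\exp_c(t\,ay)$ has at least the energy of
its inscribed polygon, with equality for $t=0$. The second variation formula
and (\ref{trace}) therefore give
$$\sum_{a=I,J,K}\nabla^2u(Y_a,Y_a)\leq
6\int|y'|^2+2\int\langle R(y,c')c',y\rangle\leq C|\nabla u|^2.$$
For the last step note that $y$ may be replaced by $y-c'$ in the curvature term.
By Bony's principle an integral curve $\gamma_t$ of $Y_a$ starting in $\km$
stays in $\km$. The Jacobi fields $\partial_t\gamma_t$ and $a\gamma_t'$ agree
at the vertices, hence everywhere. It follows that
$\nabla_t\gamma_t'=\nabla_s(a\gamma_t')=0$. Thus $\gamma_t'(0)$ is an
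integral curve of $D_a$, as required.

\medskip

Let $\Sigma$ be a minimal non-empty closed invariant subset of this
integrable set. Its leaves factor through $\IH/\IZ=S^1\times\IR^3$.
For $\xi\in\Sigma$ let $P_s$ be parallel transport along the closed geodesic
tangent to $\xi$. We regard the holonomy $U(\xi)=P_1$ as a unitary operator
for the complex structure $I$.

\medskip

{\it The dimension of $\ker(U-1)$ is constant on $\Sigma$.}
Move $\xi$ by the flow of $D_v$, where $v\in{\rm Im}\,\IH$ and $|v|=1$.
The covariant derivative of $U$ satisfies
$$U^{-1}\dot U=\pm\int_0^1P_s^{-1}F(1,v)P_s\,ds.$$
Let $\nu$ be a unit eigenvector of $U$ with eigenvalue $e^{i\phi}$,
$|\phi|\leq\pi$. Then $y=e^{-I\phi s}P_s\nu$ is periodic and
$\int|y'|^2=\phi^2$. The Bianchi identity and (\ref{inv}) give
$$R(\xi,v\xi)y=-R(vy,\xi)\xi-vR(y,\xi)\xi.$$
So (\ref{stable}) bounds the diagonal entry of $U^{-1}\dot U$ at $\nu$:
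$$\Big|\int\langle F(1,v)y,Iy\rangle\Big|\leq6\phi^2.$$
Choose a smooth function $\chi$ with support in $(-1,1)$ and $\chi(0)=1$, and
let $e^{i\phi_k}$ be the eigenvalues of $U$. For small $\varepsilon$ the sum
$\sum_k\chi(\phi_k/\varepsilon)$ is the trace of a smooth function of $U$.
Its derivative along the flow is bounded by
$6\sum_k\varepsilon^{-1}|\chi'(\phi_k/\varepsilon)|\phi_k^2=O(\varepsilon)$.
As $\varepsilon\to0$ the sum tends to $\dim\ker(U-1)$. This dimension is
therefore constant on orbits. It is also upper semicontinuous, so it is
constant on the minimal set $\Sigma$.

\medskip

{\it The set $\Sigma$ is flat.} By the previous step and compactness, the
eigenvalues $\ne1$ of the operators $U(\xi)$ stay away from $1$. Hence an arc
of the unit circle misses all their spectra. Cutting the circle there defines
$Z=\log U$. It is smooth along leaves, and $Z$ and its first covariant
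derivatives along leaves are uniformly bounded.

Consider a leaf $f:S^1\times\IR^3\to X$. The isometries $P_se^{-sZ}$ are
periodic in $s$. They identify $f^*TX$ with the pull-back of its restriction to
$\{0\}\times\IR^3$. The connection becomes $\nabla_0+b$, where $\nabla_0$ is
pulled back from $\IR^3$ and $b$ is uniformly bounded. The curvature $F_0$ of
$\nabla_0$ is bounded and satisfies $F_0\wedge F_0=0$. Thus
$$\tr(F\wedge F)=d\,\tr\big(b\wedge(F+F_0)-\tfrac13\,b\wedge b\wedge b\big)$$
is the differential of a uniformly bounded form. By (\ref{inv}) the form $F$ is
anti-self-dual, so $\tr(F\wedge F)$ is a fixed non-zero multiple of
$|F|^2$ times the volume form. By Stokes' theorem,
$$\int_{S^1\times B_r}|F|^2\leq Cr^2,$$
where $B_r\subset\IR^3$ is the ball of radius $r$ and $C$ does not depend on
the leaf. Averaging over an invariant probability measure $m$ on $\Sigma$
gives $\int_\Sigma|F|^2dm=O(1/r)$. Hence $F=0$ on the support of $m$, which
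is all of $\Sigma$ by minimality.\qed

\bigskip

\noindent
{\bf 4.} We now exclude flat integrable sets. This needs a fact about
cubic forms. Let $T$ be a hermitian vector space with an antilinear isometry
$j$ such that $j^2=-1$. Let $\sigma$ be the complex symplectic form for which
$\sigma(v,jw)$ is the hermitian product. For a complex polynomial $W$ on $T$
put $W^*=\overline{W\circ j}$.

\bigskip

{\it If $W$ is a cubic form and the Poisson bracket $\{W,W^*\}$ vanishes,
then $W=0$.}

\bigskip

To see this, choose a unitary basis $\epsilon_1,j\epsilon_1,\ldots,
\epsilon_n,j\epsilon_n$ such that $\epsilon_1$ maximizes $|W|$ on the unit
sphere. The dual coordinates $x_i,p_i$ satisfy $\{x_i,p_i\}=1$, $x_i^*=-p_i$
and $p_i^*=x_i$. In particular, $\{y,y^*\}=-|y|^2$ for a linear form $y$.
Write $x=x_1$ and $p=p_1$. Since $\epsilon_1$ is a critical point,
$$W=\lambda x^3+x(\alpha p^2+py+Q_1)+\beta p^3+p^2w+pQ_2+C.$$
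Here $\lambda,\alpha,\beta\in\IC$, while $y,w$ are linear, $Q_1,Q_2$
quadratic and $C$ cubic in the remaining coordinates. Then
$$W^*=-\bar\lambda p^3-p(\bar\alpha x^2+xy^*+Q_1^*)
+\bar\beta x^3+x^2w^*+xQ_2^*+C^*.$$
Put $Q=\alpha p^2+py+Q_1$. For a unit vector $v\perp\epsilon_1$ one has
$$W(\epsilon_1\cos t+v\sin t)=\lambda+t^2\big(Q(v)-\tfrac32\lambda\big)+O(t^3).$$
Varying the phase of $v$ shows $|Q(v)|\leq\frac32|\lambda|$. So the symmetric
matrix of $Q$ has operator norm at most $\frac32|\lambda|$, and its first row gives
$$4|\alpha|^2+|y|^2\leq9|\lambda|^2.$$
The coefficient of $x^2p^2$ in $\{W,W^*\}$ is
$$3|\alpha|^2+|y|^2-9|\lambda|^2-9|\beta|^2-|w|^2.$$
Its vanishing forces $\alpha=\beta=0$, $w=0$ and $|y|=3|\lambda|$. The part
of $\{W,W^*\}$ divisible by $x^3$ is then $-3\lambda x^3y^*$. Hence
$\lambda=0$. As $|\lambda|$ is the maximum of $|W|$ on the sphere, $W=0$.

\begin{proposition}\label{noflat}---
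If $X$ is irreducible, then $SX$ contains no flat integrable set.
\end{proposition}

\prf Let $T=T^{1,0}X$ for the complex structure $I$. Then $J$ maps $T$ onto
$\overline T$. We put $jv=J\bar v$ and normalize the holomorphic symplectic
form $\sigma$ as above. The curvature is encoded by the tensor
$$\Omega(w,x,y,z)=\sigma(R(Jw,x)y,z)\qquad(w,x,y,z\in T).$$
By (\ref{inv}) and the first Bianchi identity, $\Omega$ is symmetric and
$\Omega^*=\Omega$. By the second Bianchi identity, both
$(\nabla_v\Omega)(w,x,y,z)$ and $(\nabla_{Jv}\Omega)(w,x,y,z)$ are symmetric
in all five arguments from $T$. For $e_1,e_2,x\in T$ the Ricci identity gives
\begin{align*}
\nabla^2_{Je_1,e_2}\Omega(x,x,x,x)&=\nabla^2_{Je_1,x}\Omega(e_2,x,x,x)\\
&=\nabla^2_{x,Je_1}\Omega(e_2,x,x,x)-\Omega(R(Je_1,x)e_2,x,x,x)\\
&\qquad-3\,\Omega(e_2,R(Je_1,x)x,x,x).
\end{align*}
The first two terms of the last expression are symmetric in $e_1,e_2$. Hence
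\begin{equation}\label{jacobi}
\big(\nabla^2_{Je_1,e_2}-\nabla^2_{Je_2,e_1}\big)\Omega(x,x,x,x)
=6\,\sigma\big(R(Je_1,x)x,R(Je_2,x)x\big).
\end{equation}
The right hand side is a fixed non-zero multiple of $\{W_1,W_2\}(x)$, where
$W_i(x)=\Omega(e_i,x,x,x)$.

Suppose that $\Sigma$ is a flat integrable set. For $\xi\in SX$ put
$e_1=(\xi-iI\xi)/\sqrt2$ and $e_2=je_1$. Then $Je_1=\bar e_2$,
$Je_2=-\bar e_1$ and $W_2=-W_1^*$. Along a leaf $f:\IH\to X$ the fields
$e_i,\bar e_i$ are parallel and span the complexified tangent space of the leaf.
Trivialize the flat bundle $f^*T$ by parallel sections. Then $\Omega,W_1,W_2$
become bounded functions on $\IR^4$ with values in fixed spaces of
polynomials, and (\ref{jacobi}) reads
\begin{equation}\label{laplace}
\Delta\Omega=c_0\,\{W_1,W_2\},\qquad c_0\ne0,
\end{equation}
with $\Delta$ the Euclidean Laplacian.

Flatness implies $R(Je_i,e_k)=0$. So the polynomials $W_1,W_2$, and hence their
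bracket, are invariant under translation by $e_1$ and $e_2$. Differentiating
the polynomial identity (\ref{laplace}) in the direction $e_i$ gives
$\Delta W_i=0$. By Liouville's theorem $W_1$ and $W_2$ are constant on the leaf.
Then the bounded function $\Omega$ has constant Laplacian, which must be zero.
Thus $\{W_1,W_1^*\}=0$, and the statement on cubic forms shows
\begin{equation}\label{null}
\Omega(e_1,\cdot,\cdot,\cdot)=\Omega(e_2,\cdot,\cdot,\cdot)=0
\qquad\hbox{for all }\xi\in\Sigma.
\end{equation}

Finally we use irreducibility. The $(0,1)$-form
$Jv\mapsto\Omega_v:=\Omega(v,\cdot,\cdot,\cdot)$ with values in $S^3T^*$ is
$\bar\partial$-closed by the second Bianchi identity. The form $\sigma$ induces
a parallel skew pairing $(~,~)$ on $S^3T^*$. Therefore
$$\Theta(Jv,Jw)=(\Omega_v,\Omega_w)$$
is a $\bar\partial$-closed $(0,2)$-form on $X$ (cf.\ \cite{HS,Kapranov}).
Since $\Omega^*=\Omega$, one has $\Theta(Jv,Jjv)=\pm|\Omega_v|^2$ with a universal
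sign. So the pointwise inner product of $\Theta$ with the harmonic form
$\bar\sigma$ is a fixed non-zero multiple of $|\Omega|^2$. As $X$ is not flat
and $H^2(X,{\cal O})=\IC\bar\sigma$, we obtain
$$\Theta=c_1\bar\sigma+\bar\partial\eta,\qquad c_1\ne0,$$
for a smooth $(0,1)$-form $\eta$. Evaluate this along the leaves on
$(\bar e_1,\bar e_2)$. By (\ref{null}),
$$0=c_1+\bar e_1\big(\eta(\bar e_2)\big)-\bar e_2\big(\eta(\bar e_1)\big).$$
The last two terms are derivatives of smooth functions on $SX$ along constant
linear combinations of the $D_a$. Their integrals against an invariant
probability measure on $\Sigma$ vanish. This gives the contradiction $c_1=0$.\qed

\bigskip

\noindent
{\bf 5.} Together the two propositions yield:

\begin{theorem}\label{synge}---
Let $X$ be a compact simply connected hyperk\"ahler manifold. Then $\Lambda_L$
is connected for every $L>0$, and the injectivity radius of $X$ equals its
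conjugate radius.
\end{theorem}

\prf If $X$ is irreducible, connectedness follows from Propositions
\ref{leaves} and \ref{noflat}. On a product the energy is additive, so one can
contract the components of a loop one after the other.

The rest is Klingenberg's lifting argument \cite{Klingenberg}. Let $\rho$ be the
conjugate radius. One has $\inj(X)=\min(\rho,\ell/2)$, so we must show that
$\Lambda_{2\rho}$ contains no closed geodesic. Cut a loop
$c\in\Lambda_{2\rho}$ into two arcs of length $<\rho$, both starting at $c(0)$.
On the open ball of radius $\rho$ in $T_{c(0)}X$ the exponential map is a local
diffeomorphism. By the Gauss lemma both arcs lift to this ball, starting
from the origin. The condition that the lifts have the same end point does not
depend on the cut, and it is open and closed in $\Lambda_{2\rho}$. It holds for
constant loops, hence on all of $\Lambda_{2\rho}$. But it fails for a
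closed geodesic, whose two arcs lift to segments pointing in opposite
directions.\qed

\bigskip

Since $\rho\geq\pi/\sqrt\kappa$ by Rauch's comparison theorem, Theorems
\ref{upper} and \ref{synge} give the result announced at the beginning.

\begin{theorem}\label{main}---
For every compact simply connected hyperk\"ahler manifold one has
$$\frac{2\pi}{\sqrt\kappa}\leq2\,\inj(X)\leq\ell\leq\frac{4\pi}{\sqrt\kappa}.$$
In particular, $\ell\leq4\,\inj(X)$.\qed
\end{theorem}

Gromov \cite{Gromov} asked whether a closed Riemannian manifold of dimension
$d$ always has a closed geodesic of length at most $C(d)\,\vol^{1/d}$.
Berger's inequality \cite{Berger} says that
$\vol(X)\geq\vol(S^d)(\inj(X)/\pi)^d$, where $S^d$ is the unit sphere. So the
answer is positive for the metrics considered here:

\begin{corollary}\label{gromov}---
A compact simply connected hyperk\"ahler manifold of real dimension $4n$ has a
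closed geodesic of length at most
$4\pi\,\big(\vol(X)/\vol(S^{4n})\big)^{1/4n}$.\qed
\end{corollary}

As for flat tori and hyperbolic surfaces, every degeneration is detected by a
closed geodesic:

\begin{corollary}\label{compact}---
A set of compact simply connected hyperk\"ahler manifolds of dimension $4n$ and
volume one is relatively compact in the smooth topology, modulo diffeomorphisms,
if and only if $\ell$ has a positive lower bound on it. In this case it contains
only finitely many deformation types.
\end{corollary}

\prf On a relatively compact set $\inj(X)$, and hence $\ell$, is bounded below.
Conversely, let $\ell\geq\varepsilon$. Theorem \ref{main} gives
$\kappa\leq16\pi^2/\varepsilon^2$ and $\inj(X)\geq\varepsilon/4$. By
Ricci-flatness all sectional curvatures are at least $-(4n-2)\kappa$. Balls of
radius $\varepsilon/8$ have volume bounded below, so the diameter is bounded.
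The Cheeger--Gromov theorem and elliptic regularity for Einstein metrics now give
smooth subconvergence (cf.\ \cite{Anderson}), also of the parallel tensors
$I,J,K$. By Kuranishi's theorem, all complex structures close enough to a given
one are deformations of it. This proves the last assertion.\qed

\bigskip

Inside the positive cone, the boundary of the K\"ahler cone is cut out by
rational curves (see the last section of \cite{Huy}). Near such a wall the
degeneration can be quantified.

\begin{corollary}---
If $C\subset(X,I)$ is a rational curve, then
$\ell^2\leq4\pi\int_C\omega_I$.
\end{corollary}

\prf The normalization of $C$ is a branched holomorphic sphere, so its Gauss
curvature is at most $\kappa$. By the Gauss--Bonnet formula
$\kappa\int_C\omega_I\geq4\pi$. Now apply Theorem \ref{upper}.\qed

\bigskip

\noindent
{\bf 6.} We end with comments on earlier work and on the limits of the result.

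Testing a closed geodesic $\gamma$ with the parallel fields $a\gamma'$ is
Synge's method. For K3 surfaces it goes back to Bourguignon and Yau, who showed
that the curvature vanishes along a stable closed geodesic
(see \cite{Bourguignon}). The fields $a\gamma'$ are then only null for the index
form, and Sections {\bf 3} and {\bf 4} deal with this degeneracy in all dimensions.
Closed geodesics on Ricci-flat K3 surfaces are studied further in
\cite{GD,Lye,Oliveira}.

Anderson's work \cite{Anderson} gives $\kappa\leq C(n)\,\inj(X)^{-2}$ for all
closed Ricci-flat manifolds, with a non-explicit constant. It gives no bound in
terms of $\ell$, and no inequality in the other direction. For simply connected
four-manifolds with bounded Ricci curvature, Wu and Zhu \cite{WZ} bound $\ell$ in
terms of an upper diameter bound and a lower volume bound. Corollary
\ref{gromov} is uniform under collapse as well. I am not aware of an earlier
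proof of either of the outer inequalities in Theorem \ref{main}, even with
constants depending on $n$.

The proof of Theorem \ref{upper} is in the spirit of the differential
inequalities for isoperimetric profiles in \cite{BP}. The function used there is
suggested by the Gibbons--Hawking ansatz \cite{GH}, where $1/E$, evaluated on the
circle orbits, is a harmonic function of the moment map. For the Taub--NUT metric
this function is $1/(4\pi|A|)+\kappa/(16\pi^2)$, which explains the constant
$4\pi$. The constant $2\pi$ is realized by the great circles on the exceptional
sphere of the Eguchi--Hanson metric. Both models are non-compact, and the optimality
of the constants for compact $X$ is not proved here. Simple connectedness is needed
for the first inequality, as the product of a K3 surface and a small flat torus shows.

Finally, irreducible hyperk\"ahler manifolds of fixed dimension with $b_2\geq5$
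form finitely many deformation types \cite{EFGMS,EM}. By \cite{DL} the same holds,
for any $b_2$, among those of volume one and bounded diameter. That theorem also
yields the last assertion of Corollary \ref{compact}, once the diameter bound is
known. The present note does not prove unconditional finiteness for $b_2\leq4$.
By Corollary \ref{compact}, finiteness in dimension $4n$ is equivalent to the
existence of an $\varepsilon(n)>0$ such that every deformation type carries a
hyperk\"ahler metric of volume one without closed geodesics shorter than
$\varepsilon(n)$.

\bigskip

\end{document}
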